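\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corthm}{Corollary}[theorem]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{keylemma}{Key Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\End}{\mathrm{End}^1(M)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The closing lemma with critical points]{The $C^1$ closing lemma for endomorphisms with critical points, and obstructions to transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Pugh's $C^1$ closing lemma, and Ma\~n\'e's ergodic closing lemma in its measure form, for every $C^1$ self-map of a closed manifold, with no assumption on the critical set. As an application, every transitive map with a critical point either has a dominated splitting or is a $C^1$ limit of maps with a sink. This removes the robustness hypothesis from theorems of Lizana--Ranter and Lizana--Potrie--Pujals--Ranter. It follows that transitive maps are nowhere dense on even-dimensional spheres and on all closed surfaces other than the torus and the Klein bottle.
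\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\geq1$, and let $\End$ be the space of $C^1$ maps $M\to M$, or \emph{endomorphisms}, with the $C^1$ topology. A point is \emph{critical} for $f$ if $Df$ is not invertible there. A point is \emph{nonwandering} if each of its neighborhoods $V$ meets $f^n(V)$ for some $n\geq1$. The map $f$ is \emph{transitive} if some forward orbit is dense, and \emph{robustly transitive} if all maps near $f$ are transitive.

For diffeomorphisms, the passage from recurrence to weak hyperbolicity goes through periodic orbits. One closes a recurrent orbit, and shows that in the absence of domination the closed orbit can be made into a sink or a source \cite{Mane,BDP}. For maps with critical points the first step has not been available in general. The purpose of this paper is to supply it.

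\begin{theorem}[Closing lemma]\label{A}
Let $f\in\End$ and let $x$ be a nonwandering point of $f$. Every neighborhood of $f$ in $\End$ contains a map for which $x$ is periodic.
\end{theorem}

The invariant probability carried by a periodic orbit is called a \emph{periodic measure}.

\begin{theorem}[Ergodic closing lemma]\label{B}
Let $f\in\End$ and let $\mu$ be an ergodic invariant probability of $f$. There are maps $g_n\to f$ in $\End$ with periodic orbits $\gamma_n$ such that the periodic measures on $\gamma_n$ converge weakly to $\mu$, and $\gamma_n$ converges to $\supp\mu$ in the Hausdorff distance.
\end{theorem}

We recall what was known. For diffeomorphisms Theorem~\ref{A} is due to Pugh \cite{Pugh}, with a simpler proof by Mai \cite{Mai}, and Young \cite{Young} treated maps of the interval. Wen proved it for endomorphisms without critical points \cite{Wen91}, and then with finitely many \cite{Wen92}. Ikeda \cite{Ikeda} allowed finitely many critical points in the nonwandering set. These hypotheses already fail for a transitive surface map with a fold. Rovella and Sambarino \cite{RS} proved the closing lemma for a residual set of endomorphisms, using the fact that for such maps each forward orbit meets the critical set at most $d$ times. Their theorem does not give Theorem~\ref{A}, since the perturbation that makes $f$ generic may destroy the recurrence of $x$. Theorem~\ref{B} is due to Ma\~n\'e \cite{Mane} for diffeomorphisms, and to Moriyasu \cite{Moriyasu} and Castro \cite{Castro} for maps without critical points.

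Lizana and Ranter \cite{LR} found a way to study robust transitivity without a closing lemma. They proved that a robustly transitive surface map with a critical point is partially hyperbolic, and that only the torus and the Klein bottle carry robustly transitive maps. Lizana, Potrie, Pujals and Ranter \cite{LPPR} obtained a dominated splitting in every dimension. Both papers flatten the map near its critical set and then use the transitivity of the flattened map, so both need robustness. With Theorems~\ref{A} and~\ref{B} one can work with a single map and a single recurrent orbit.

A \emph{sink} is a periodic orbit whose return derivative has spectral radius less than one. Dominated splittings and partial hyperbolicity are recalled in \S\ref{sec:prelim}.

\begin{theorem}\label{C}
Let $f\in\End$ and let $\Lambda\subseteq M$ be an infinite compact set. Assume one of the following.
\begin{enumerate}[label=\rm(\alph*)]
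\item $\Lambda$ is the closure of the forward orbit of a recurrent point, and contains a critical point.
\item $\Lambda$ is the support of an ergodic probability $\mu$ with $\int\log|\det Df|\,d\mu\leq0$.
\end{enumerate}
Then either $\Lambda$ has a dominated splitting, or there are maps $g_n\to f$ with sinks converging to $\Lambda$ in the Hausdorff distance.
\end{theorem}

A map with a sink is not transitive. So case (a) with $\Lambda=M$ contains the main theorem of \cite{LPPR}. On surfaces we obtain an exact alternative, which contains \cite[Theorem A]{LR}.

\begin{corthm}\label{C1}
A transitive surface endomorphism with a critical point is partially hyperbolic if and only if it is not a $C^1$ limit of maps with a sink.
\end{corthm}

The topological obstructions of \cite{LR,LPPR} say that on certain manifolds the set of transitive maps has empty interior. The same is true of its closure.

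\begin{corthm}\label{C2}
Suppose that $d\geq2$ and that $TM$ has no proper nonzero continuous subbundle. Then the transitive maps are nowhere dense in $\End$. This applies to even-dimensional spheres, and to all closed surfaces other than the torus and the Klein bottle.
\end{corthm}

\begin{corthm}\label{C3}
For $f$ in a residual subset of $\End$, every ergodic probability is a limit of periodic measures of $f$. Moreover, every set $\Lambda$ as in Theorem~\ref{C} either has a dominated splitting or lies in the closure of the union of the sinks of $f$.
\end{corthm}

Both closing lemmas come from the following local statement. Its point is that $K$ does not depend on the past of $x_t$, along which the derivative may degenerate in any way.

\begin{mainthm}
Let $f\in\End$ and let $\U$ be a neighborhood of $f$. There is an integer $K\geq1$ such that for every $\sigma>0$ there is $s_0>0$ with the following property. Let $x_0,\dots,x_t$ be a piece of orbit of $f$, let $0<s\leq s_0$, and suppose that:
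\begin{enumerate}[label=\rm(H\arabic*)]
\item $\dist(x_j,x_t)\leq s$ for some $j<t$;
\item $\dist(x_i,x_j)\geq s/2$ whenever $i\neq j$ and both points are within $Ks$ of $x_t$;
\item $\dist(f^l(x_t),x_t)\geq\sigma$ for $1\leq l\leq K$.
\end{enumerate}
Then there are an index $a<t$ with $\dist(x_a,x_t)\leq Ks$, a map $g\in\U$, and a cycle
\[
z_{a+1}\mapsto z_{a+2}\mapsto\dots\mapsto z_t\mapsto z_{a+1}
\]
of $g$ such that $\dist(z_j,x_j)\leq Ks$ for $a<j\leq t$.
\end{mainthm}

Several ideas are taken from earlier work. Spreading a displacement over many iterates, and ordering directions by their growth, go back to Pugh and Mai. Perturbing along the past of a return, with a target that depends on that past, is Wen's idea. The counting in the proof of Theorem~\ref{B} adapts Ma\~n\'e's. The minimal rank argument for Theorem~\ref{C} is a linear version of the one in \cite{LR,LPPR}. The new ingredient is the Key Lemma of \S\ref{sec:key}, which inverts no matrix.

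We do not prove a connecting lemma for endomorphisms, and our methods say nothing about the $C^r$ topology for $r>1$.

\subsection{Sketch of the proof}
\begin{enumerate}
\item Rescale a neighborhood of $x_t$ by $1/s$. The earlier points of the orbit form a set $P\subset\R^d$. We want to move $x_t$ near some point of $P$ by pushes made at the times $t-k$. The support of a push contains no earlier point as soon as its forward image misses $P$.
\item The Key Lemma says that this can be done for any bounded sequence of matrices. Directions of strongest growth are treated by many small pushes in the far past. A direction outside the image of a singular product is treated by one push with a large support. The remaining directions are treated by induction in a quotient (\S\ref{sec:key}).
\item Since singular matrices are allowed, the set of all data is compact. This gives the uniform constant $K$ (\S\ref{sec:uniform}).
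\item One last push, for which (H2) leaves room, closes the orbit (\S\ref{sec:main}).
\item Every close return produces a time satisfying (H1) and (H2), which gives Theorem~\ref{A}. Such times have a definite density, which gives Theorem~\ref{B} (\S\ref{sec:consequences}).
\item Along a recurrent orbit, either a small change of the derivatives makes their product vanish, or there is a dominated splitting. In the first case closing the orbit creates a sink (\S\ref{sec:domination}).
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Dominated splittings}
A \emph{full orbit} of $f$ is a sequence $(y_j)_{j\in\mathbb Z}$ with $f(y_j)=y_{j+1}$. The full orbits form a compact space $M_f$ on which the shift is a homeomorphism. Each ergodic probability of $f$ is the projection of an ergodic probability of the shift. We use the definition of \cite{LR,LPPR}.

\begin{defi}
A compact set $\Lambda$ with $f(\Lambda)=\Lambda$ has a \emph{dominated splitting} if there are $0<\kappa<d$, $\ell\geq1$ and $\alpha>0$ with the following property. Along each full orbit $(y_j)$ in $\Lambda$ there are splittings $T_{y_j}M=E_j\oplus F_j$ with $\dim F_j=\kappa$ such that:
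\begin{itemize}
\item[-] $Df(E_j)\subseteq E_{j+1}$ and $Df(F_j)=F_{j+1}$;
\item[-] the angle between $E_j$ and $F_j$ is at least $\alpha$;
\item[-] $|Df^\ell v|\leq\frac12|Df^\ell w|$ for all unit vectors $v\in E_j$ and $w\in F_j$.
\end{itemize}
A surface endomorphism is \emph{partially hyperbolic} if $M$ has a dominated splitting and some iterate of $Df$ uniformly expands $F$.
\end{defi}

We need three facts from \cite[\S2]{LR} and \cite[\S2]{LPPR}. The splitting depends continuously on the full orbit. The space $E_0$ depends only on $y_0$, and so defines a continuous subbundle of $TM$ over $\Lambda$. Partial hyperbolicity is equivalent to the existence of an invariant expanding cone field, and is an open property.

\subsection{Perturbation tools}

\begin{lemma}\label{bump}
Let $\U$ be a neighborhood of $f\in\End$. There are $\eps,\rho_0>0$ with the following property. Let $B(z_j,\rho_j)$ be finitely many disjoint balls with $\rho_j\leq\rho_0$, and let $\dist(f(z_j),w_j)\leq3\eps\rho_j$. Then some $g\in\U$ equals $f$ outside these balls and satisfies $g(z_j)=w_j$ for all $j$.
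\end{lemma}

\begin{proof}
Fix a smooth function $\beta$ equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. In the exponential chart at $f(z_j)$, add to $f$ the vector $\beta(\dist(\cdot,z_j)/\rho_j)\exp^{-1}_{f(z_j)}(w_j)$. The supports are disjoint, so the total change has $C^1$ size $O(\eps)$.
\end{proof}

\begin{lemma}[Franks \cite{Franks}; see \cite{LR} for endomorphisms]\label{franks}
Let $\U$ be a neighborhood of $f\in\End$. There are $\eps>0$ and a neighborhood $\U'$ of $f$ with the following property. Let $g\in\U'$, let $S\subset M$ be finite, and for $y\in S$ let $B_y:T_yM\to T_{g(y)}M$ be linear with $\|B_y-Dg_y\|<\eps$. Then some $\tilde g\in\U$ satisfies $\tilde g(y)=g(y)$ and $D\tilde g_y=B_y$ for all $y\in S$.
\end{lemma}

The next result is used only for sets without critical points.

\begin{lemma}[Bonatti--Gourmelon--Vivier \cite{BGV}]\label{bgv}
Given $d$, $L$ and $\eps>0$, there are $\ell$ and $T$ with the following property. Consider a periodic sequence in $GL(d,\R)$ of period greater than $T$, whose terms and their inverses have norm at most $L$. Either it has a dominated splitting with constant $\ell$, or it has an $\eps$-perturbation, of the same period, whose product over a period has all its eigenvalues of the same modulus.
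\end{lemma}

\section{The Key Lemma}\label{sec:key}

\subsection{Moves and routes}
Fix $\eps>0$ and $L\geq1$. Let $V$ be a Euclidean space, $A_0:\R^d\to V$ a surjective linear map, and $B_1,B_2,\dots$ any $d\times d$ matrices of norm at most $L$. Put
\[
A_k=A_0B_1\cdots B_k .
\]
Let $P\subseteq V$ be a nonempty closed set, and let $D_r\subset\R^d$ be the closed ball of radius $r$ about $0$. In the application $A_k$ is the derivative of $f^k$ at $x_{t-k}$. The quotients in the proof are the reason for allowing a general $V$.

\begin{defi}
A \emph{move of level $k\geq1$} takes a point $p\in V$ to $p+A_{k-1}e$, where $e\in\R^d$ satisfies, for some $r>0$,
\begin{equation}\label{legal}
|e|<\eps r\qquad\text{and}\qquad (p+A_kD_r)\cap P=\emptyset .
\end{equation}
A \emph{route} is a finite, possibly empty, succession of moves that starts at $0$ and has strictly decreasing levels.
\end{defi}

The set $p+A_kD_r$ is compact. Hence a succession of moves that is allowed from a point $p$ is also allowed, with the same $k$, $e$ and $r$, from all points near $p$.

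\begin{keylemma}
If $0\notin P$, then for every $c>0$ some route ends at a point $p$ with $0<\dist(p,P)<c$.
\end{keylemma}

\begin{proof}
We use induction on $\dim V$. If $\dim V=0$ the hypothesis cannot hold. So let $\dim V>0$, and note that $A_0\neq0$. We first find a subspace $W\neq\{0\}$ of $V$ such that:
\begin{itemize}
\item[$(\ast)$] if $w\in W$ and the segment $[0,w]$ misses $P$, then there are routes that end arbitrarily close to $w$.
\end{itemize}

\smallskip
\emph{Case I: $A_k\neq0$ for all $k$.} Along a subsequence, $A_k/\|A_k\|$ converges to a map $A\neq0$. Put $W=\im A$. Let $w=Av$ be as in $(\ast)$, and let $3\rho>0$ be the distance from $[0,w]$ to $P$. Choose an integer $m$ with $L|v|/m<\eps\rho$. For $k$ in the subsequence put
\[
r=\frac{\rho}{\|A_k\|},\qquad e=\frac{B_kv}{m\|A_k\|}.
\]
Then $|e|<\eps r$, and $A_kD_r$ lies in the ball of radius $\rho$. So \eqref{legal} holds at every point $p$ within $\rho$ of $[0,w]$. The displacement $A_{k-1}e=A_kv/(m\|A_k\|)$ tends to $w/m$ as $k\to\infty$ in the subsequence. Using $m$ large levels from the subsequence, we get a route that stays within $\rho$ of $[0,w]$ and ends as close to $w$ as we wish. Its levels can all be taken larger than any given number.

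\smallskip
\emph{Case II: $A_{k_0}=0$ and $A_{k_0-1}\neq0$ for some $k_0\geq1$.} Put $W=\im A_{k_0-1}$. For every $r$ the set $A_{k_0}D_r=\{0\}$ misses $P$. So a single move of level $k_0$ takes $0$ to any point of $W$.

\smallskip
We now construct the route. If $\dist(0,P)<c$, the empty route will do, so assume $\dist(0,P)\geq c$.

Suppose first that some $w_1\in W$ has $\dist(w_1,P)<c$. Let $w$ be the first point of $[0,w_1]$ whose distance to $P$ equals $\max\{c/2,\dist(w_1,P)\}$. Then $[0,w]$ misses $P$ and $0<\dist(w,P)<c$, so $(\ast)$ finishes the proof.

Suppose now that $\dist(W,P)\geq c$. Let $\pi$ be the orthogonal projection onto $W^\perp$, and let $P'$ be the closure of $\pi(P)$. Then $0\notin P'$. The induction hypothesis, applied to $\pi A_0$ and $P'$, gives a route in $W^\perp$ that ends at a point $p'$ with $0<\dist(p',P')<c$. In Case II we have $\pi A_{k-1}=0$ for $k\geq k_0$. The moves of those levels then do nothing, and we delete them.

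Use the levels, vectors and radii of this route in $V$, starting from any point $w\in W$. Condition \eqref{legal} holds at each step, because it holds after projection. The end point is $w+q$, where $q$ does not depend on $w$ and $\pi(q)=p'$. Since $\dist(p',\pi(P))<c$, we can choose $w\in W$ with $\dist(w+q,P)<c$. This distance is positive, being at least $\dist(p',P')$.

The segment $[0,w]$ lies in $W$, so it misses $P$. By $(\ast)$ there is a route ending very close to $w$. In both cases its levels can be taken larger than those just used. The concatenation is a route that ends as close to $w+q$ as we wish.
\end{proof}

\subsection{A uniform version}\label{sec:uniform}
From now on $V=\R^d$ and $A_0$ is the identity.

\begin{prop}\label{uniform}
Given $d$, $L$, $\eps$ and $c$, there is an integer $K_0$ with the following property. Let $B_1,B_2,\dots$ have norm at most $L$, and let $P\subset\R^d$ be closed with $\frac12\leq\dist(0,P)\leq1$. Then there are $N\leq K_0$, vectors $u_0,\dots,u_N$ of norm at most $K_0$ with $u_N=0$, and radii $r_1,\dots,r_N\in[1/K_0,K_0]$ such that:
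\begin{enumerate}[label=\rm(\roman*)]
\item $|u_{k-1}-B_ku_k|\leq\eps r_k$ for $1\leq k\leq N$;
\item $\dist\big(A_k(u_k+D_{r_k}),P\big)\geq1/K_0$ for $1\leq k\leq N$;
\item $\dist(u_0,P)<c$.
\end{enumerate}
\end{prop}

\begin{proof}
First fix $(B_k)$ and $P$, and take the route given by the Key Lemma. Let $N$ be its largest level, or $0$ if it is empty. Let $e_k$ and $r_k$ be the data of its move of level $k$, and put $e_k=0$ if that level is not used. Define
\[
u_N=0,\qquad u_{k-1}=B_ku_k+e_k .
\]
Then $A_{k-1}u_{k-1}=A_ku_k+A_{k-1}e_k$. So $A_ku_k$ is the position of the route after all its moves of level greater than $k$. No position lies in $P$. At an unused level we can therefore choose $r_k>0$ so small that $A_k(u_k+D_{r_k})$ misses $P$. Now (i)--(iii) hold for some constant $K_0$.

Identify $P$ with the function $\dist(\cdot,P)$. Give these functions the topology of locally uniform convergence, and give the sequences $(B_k)$ the product topology. A limit of distance functions is the distance function of its zero set. So, by the Arzel\`a--Ascoli theorem, the pairs $((B_k),P)$ in the statement form a compact space. The same $N$, $e_k$ and $r_k$ give (i)--(iii) on a neighborhood of a given pair, with $K_0$ replaced by $2K_0$. A finite cover finishes the proof.
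\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

Let $L\geq1$ bound $\|Df\|$, and let $\eps$ be given by Lemma~\ref{bump}. Put
\[
c=\min\{\eps/(4L),\,1/16\}.
\]
Take $K_0$ from Proposition~\ref{uniform}, and set $K=2K_0+2$. Fix $\sigma>0$. Below, $s$ is small and $o(1)$ tends to $0$ with $s$, in a way that depends only on $f$, $\U$ and $\sigma$.

\subsection{The last iterates are far apart}
Suppose $j<t$ and $\dist(x_j,x_t)\leq Ks$. If $t-j\leq K$, applying $f^{t-j}$ gives $\dist(x_t,f^{t-j}(x_t))\leq L^KKs<\sigma$, which contradicts (H3). Thus
\begin{equation}\label{long}
j<t\ \text{ and }\ \dist(x_j,x_t)\leq Ks\quad\Longrightarrow\quad t-j>K .
\end{equation}
In particular $t>K$, by (H1). For $0\leq k<l\leq K$, the map $f^l$ sends $x_{t-l}$ to $x_t$ and $x_{t-k}$ to $f^{l-k}(x_t)$. So (H3) also gives
\begin{equation}\label{apart}
\dist(x_{t-k},x_{t-l})\geq\sigma L^{-K}.
\end{equation}

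\subsection{The candidate cycle}
Choose orthonormal frames at $x_{t-K},\dots,x_t$, and write
\[
\phi_k(u)=\exp_{x_{t-k}}(su).
\]
Let $B_k$ be the matrix of $Df$ at $x_{t-k}$ for $1\leq k\leq K$, and let $B_k=0$ for $k>K$. Since $Df$ is uniformly continuous, for $|u|\leq2K_0$ and $1\leq k\leq K$ we have
\begin{equation}\label{linear}
\phi_{k-1}^{-1}\circ f\circ\phi_k(u)=B_ku+o(1),\qquad
\phi_0^{-1}\circ f^k\circ\phi_k(u)=A_ku+o(1).
\end{equation}

Let $P$ be the set of points $\phi_0^{-1}(x_j)$, where $j<t$ and $\dist(x_j,x_t)$ is at most half the injectivity radius of $M$. By (H1) and (H2), $\frac12\leq\dist(0,P)\leq1$. Take $N$, $u_k$ and $r_k$ from Proposition~\ref{uniform}.

By (iii) there is $a<t$ with $|u_0-\phi_0^{-1}(x_a)|<c$. Then $\dist(x_a,x_t)\leq(K_0+1)s$, so $a<t-K<t-N$ by \eqref{long}. Define
\[
z_j=x_j\quad(a<j<t-N),\qquad z_{t-k}=\phi_k(u_k)\quad(0\leq k\leq N).
\]
Then $\dist(z_j,x_j)\leq K_0s$ for all $j$, and $z_{t-N}=x_{t-N}$. Hence $f(z_j)=z_{j+1}$ for $a<j<t-N$. We correct the remaining steps in the balls
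\[
U_0=B(z_t,s/4),\qquad U_k=B(z_{t-k},sr_k/2)\quad(1\leq k\leq N).
\]
They are pairwise disjoint for small $s$, by \eqref{apart}.

\subsection{The balls miss the rest of the cycle}
Let $a<j<t-N$, and suppose that $x_j\in U_k$ with $k\geq1$. For small $s$ we have $U_k\subseteq\phi_k(u_k+D_{r_k})$. By \eqref{linear}, the point $\phi_0^{-1}(x_{j+k})$ is within $o(1)$ of $A_k(u_k+D_{r_k})$. But $j+k<t$, so this point belongs to $P$. This contradicts (ii).

Suppose instead that $x_j\in U_0$. We have $\dist(z_t,x_a)\leq2cs\leq s/8$ for small $s$. So $\dist(x_j,x_a)<s/2$, and both points are within $Ks$ of $x_t$. As $j\neq a$, this contradicts (H2).

\subsection{The corrections are small}
By (i), \eqref{linear} and the bound $r_k\geq1/K_0$, for $1\leq k\leq N$ we have
\[
\dist(f(z_{t-k}),z_{t-k+1})\leq s(\eps r_k+o(1))\leq3\eps\cdot\frac{sr_k}{2}.
\]
Also $z_{a+1}=x_{a+1}=f(x_a)$, so
\[
\dist(f(z_t),z_{a+1})\leq2Lcs\leq3\eps\cdot\frac s4 .
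\]
Lemma~\ref{bump} gives $g\in\U$, equal to $f$ outside $U_0\cup\dots\cup U_N$, with $g(z_{t-k})=z_{t-k+1}$ for $1\leq k\leq N$ and $g(z_t)=z_{a+1}$. The other points $z_j$ lie outside the balls, so $g(z_j)=z_{j+1}$ for them as well. \qed

\section{Consequences of Main Theorem}\label{sec:consequences}

Hypotheses (H1) and (H2) are obtained by a standard selection.

\begin{lemma}\label{select}
Let $x_0,\dots,x_n$ be distinct points, with $n\geq1$ and $\dist(x_0,x_n)\leq\delta$, and let $K\geq1$. There are $0<t\leq n$ and $0<s\leq\delta$ such that $\dist(x_t,x_n)\leq2K\delta$ and $x_0,\dots,x_t$ satisfies {\rm(H1)} and {\rm(H2)}.
\end{lemma}

\begin{proof}
Start with $t=n$ and $s=\dist(x_0,x_n)$, so that (H1) holds. If (H2) fails for some $i<j\leq t$, replace $t$ by $j$ and $s$ by $\dist(x_i,x_j)$. Then (H1) still holds, the point $x_t$ has moved by at most $Ks$, and $s$ has been more than halved. There are only finitely many distances, so the process stops. The total displacement is at most $K\delta(1+\frac12+\cdots)$.
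\end{proof}

\subsection{Proof of Theorem A}
We may assume that $x$ is not periodic. Given a neighborhood $\U_1$ of $f$, choose a smaller one $\U$ such that $hgh^{-1}\in\U_1$ for all $g\in\U$ and all diffeomorphisms $h$ sufficiently $C^1$ close to the identity. It suffices to find maps in $\U$ with periodic points arbitrarily close to $x$, since such a point can then be sent to $x$ by some such $h$.

Let $K$ be given by the Main Theorem for $\U$. As $x$ is not periodic, there is $\sigma>0$ such that $\dist(f^l(y),y)\geq\sigma$ for $1\leq l\leq K$ and all $y$ near $x$. For small $\delta$, take a piece of orbit $x_0,\dots,x_n$ with $n\geq1$ and both ends within $\delta/2$ of $x$.

If two of its points coincide, then $x_n$ is already periodic for $f$. Otherwise Lemma~\ref{select} provides $t$ and $s$ satisfying (H1) and (H2), and (H3) holds because $x_t$ is near $x$. The Main Theorem gives $g\in\U$ with a periodic point $z_t$ within $(3K+1)\delta$ of $x$. \qed

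\medskip
The same argument locates the whole periodic orbit when $x$ is recurrent.

\begin{prop}\label{recurrent}
Let $x$ be recurrent and not periodic, and let $\Lambda$ be the closure of its forward orbit. There are maps $g_n\to f$ with periodic points $p_n\to x$ whose orbits converge to $\Lambda$ in the Hausdorff distance.
\end{prop}

\begin{proof}
The points of the orbit of $x$ are distinct. In the proof above take $x_0=x$, and do not conjugate. The cycle obtained lies within $K\delta$ of $\Lambda$. Let $\U$ shrink to $f$, choosing $\delta$ each time so that $K\delta\to0$. Finally, $g_n^j(p_n)\to f^j(x)$ for each $j$, so the cycles accumulate on all of $\Lambda$.
\end{proof}

\subsection{Proof of Theorem B}
If $\mu$ is a periodic measure there is nothing to prove. Otherwise ergodicity implies that the periodic points have measure zero. Let $\hat\mu$ be the ergodic lift of $\mu$ to $M_f$. Fix a neighborhood $\U$ of $f$, with its constant $K$. Fix also $\eta>0$ and a finite set $\Phi$ of continuous functions on $M$.

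For small $\delta$, the Voronoi cells of a maximal $\delta/2$-separated set give a finite partition of $M$ into sets of diameter at most $\delta$. Each closed ball of radius $2K\delta$ meets at most $C$ cells, where $C$ depends only on $M$ and $K$.

Let $G$ be the set of full orbits $(y_j)$ such that
\begin{gather*}
\dist(f^l(y_0),y_0)\geq\sigma\qquad(1\leq l\leq m),\\
\Big|\frac1q\sum_{k=0}^{q-1}\varphi(y_{-k})-\int\varphi\,d\mu\Big|<\eta\qquad(q\geq m,\ \varphi\in\Phi).
\end{gather*}
By Birkhoff's theorem we can choose first $m\geq K$ and then $\sigma>0$ so that $\hat\mu(G)>1-1/C$. Choose a full orbit $(x_j)$ in $\supp\mu$ that contains no periodic point, and whose forward shifts visit $G$ with frequency $\hat\mu(G)$. Its points are distinct. Now take $\delta$ small.

For all but finitely many $n\geq0$, there is a last time $n'\in[0,n)$ at which the orbit was in the cell of $x_n$. Apply Lemma~\ref{select} to $x_{n'},\dots,x_n$. It gives a time $t(n)\in(n',n]$ with $\dist(x_{t(n)},x_n)\leq2K\delta$.

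A given time $t$ equals $t(n)$ for at most $C$ values of $n$. Indeed, the cell of $x_n$ must meet the closed ball of radius $2K\delta$ about $x_t$, and for a fixed cell the intervals $(n',n]$ are disjoint. So the set of times $t(n)$ has lower density at least $1/C$. It therefore contains a time $t$ such that $(x_{t+j})_j\in G$.

For this $t$, (H3) holds. The Main Theorem gives $g\in\U$ and a cycle that follows $x_{a+1},\dots,x_t$ within $K\delta$, where $\dist(x_a,x_t)\leq K\delta$. The argument for \eqref{long}, with $m$ in place of $K$, shows that $t-a>m$ when $\delta$ is small. Hence, for small $\delta$, the average of each $\varphi\in\Phi$ over the cycle is within $2\eta$ of $\int\varphi\,d\mu$.

The cycle lies within $K\delta$ of $\supp\mu$. Letting $\U$, $\eta$ and $\Phi$ vary, with $K\delta\to0$, we obtain periodic measures converging to $\mu$. Weak convergence forces the cycles to accumulate on all of $\supp\mu$. \qed

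\section{Domination or sinks}\label{sec:domination}

This section proves Theorem~\ref{C}. As before, $L\geq1$ bounds $\|Df\|$.

\subsection{Sets containing a critical point}
Let $x$ be recurrent, and let $\Lambda$ be the closure of its forward orbit. Assume that $\Lambda$ is infinite and contains a critical point. In this subsection we write $x_t=f^t(x)$ and $A_t=Df_{x_t}$.

For $0\leq a<b$, an \emph{$\eps$-product over $[a,b)$} is a map $B_{b-1}\cdots B_a$, where each $B_t:T_{x_t}M\to T_{x_{t+1}}M$ is linear and $\|B_t-A_t\|<\eps$. Let $\kappa(\eps)$ be the least rank of an $\eps$-product. The orbit accumulates on a critical point, so $\kappa(\eps)<d$.

\begin{lemma}\label{rank}
If $\kappa=\kappa(\eps)>0$ for some $\eps>0$, then $\Lambda$ has a dominated splitting.
\end{lemma}

\begin{proof}
Let $\Pi$ be an $\eps$-product of rank $\kappa$ over an interval $[a,n)$. There are arbitrarily large $m$ for which $x_m$ is very close to $x_a$. Parallel transport then turns $\Pi$ into an $\eps$-product $\Pi'$ of rank $\kappa$ over $[m,m+n-a)$. For $n\leq t\leq m$ put
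\[
F_t=A_{t-1}\cdots A_n(\im\Pi),\qquad E_t=\ker(\Pi'A_{m-1}\cdots A_t).
\]
The $\eps$-product $\Pi'A_{m-1}\cdots A_n\Pi$ has rank at least $\kappa$. Hence $\dim F_t=\kappa$ and $T_{x_t}M=E_t\oplus F_t$. Clearly $A_tE_t\subseteq E_{t+1}$ and $A_tF_t=F_{t+1}$. Moreover:
\begin{itemize}
\item[$(\dagger)$] no $\eps$-product over an interval $[t,t')\subseteq[n,m)$ sends a nonzero vector of $F_t$ into $E_{t'}$.
\end{itemize}
Otherwise, inserting it in $\Pi'A_{m-1}\cdots A_n\Pi$ would give a rank less than $\kappa$.

\smallskip
\emph{Uniform angle.} Let $w\in F_t$ be a unit vector, with $n\leq t<m$. If $\dist(A_tw,E_{t+1})<\eps$, a rank one change of $A_t$ contradicts $(\dagger)$. Thus $|A_tw|\geq\eps$, and every unit vector of $F_{t+1}$ is at distance at least $\eps/L$ from $E_{t+1}$. So for $n<t\leq m$ the projection $\pi_t$ onto $E_t$ along $F_t$ has norm at most $C=1+L/\eps$.

\smallskip
\emph{Domination.} Put $\theta=\eps/(2LC)$. Let $n<t<m-\ell$, and write $A^\ell=A_{t+\ell-1}\cdots A_t$. Suppose that unit vectors $v\in E_t$ and $w\in F_t$ satisfy $|A^\ell v|>\frac12|A^\ell w|$. Define
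\[
B_t=A_t\big(I+\theta\langle\cdot,w\rangle v\big),\qquad B_j=A_j(I+\theta\pi_j)\quad(t<j<t+\ell).
\]
These maps are within $\eps/2$ of the corresponding $A_j$. Their product sends $w$ to $u=w'+v'$, where
\[
w'=A^\ell w\in F_{t+\ell},\qquad v'=\theta(1+\theta)^{\ell-1}A^\ell v\in E_{t+\ell}.
\]
If $\ell$ is large in terms of $\eps$ and $L$ only, then $L|w'|<\eps|u|$. The map
\[
B_{t+\ell}=A_{t+\ell}-\frac{\langle\cdot,u\rangle}{|u|^2}\,A_{t+\ell}w'
\]
is then within less than $\eps$ of $A_{t+\ell}$, and sends $u$ to $A_{t+\ell}v'\in E_{t+\ell+1}$. This contradicts $(\dagger)$. So $|A^\ell v|\leq\frac12|A^\ell w|$ for all such $v$ and $w$.

\smallskip
\emph{Passage to the limit.} Let $m\to\infty$ along a subsequence for which each $E_t$ converges. We obtain splittings at all $x_t$ with $t>n$, with the same constants. Let $(y_j)$ be a full orbit in $\Lambda$. Each $y_{-k}$ is a limit point of $(x_t)$, so there are times $t_k\to\infty$ with $x_{t_k+j}\to y_j$ for all $j$. A diagonal limit of the splittings is a splitting along $(y_j)$ with the same constants. The bound $|A_tw|\geq\eps|w|$ on $F_t$ ensures that the limit of $F$ is mapped onto itself.
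\end{proof}

\begin{proof}[Proof of Theorem \ref{C} in case {\rm(a)}]
Suppose that $\Lambda$ has no dominated splitting. Let $\U$ be any neighborhood of $f$, and take $\eps$ from Lemma~\ref{franks}. By Lemma~\ref{rank}, some $\eps$-product $B_{b-1}\cdots B_a$ is zero.

Let $g_n$ and $p_n$ be given by Proposition~\ref{recurrent}. For large $n$, the points $g_n^t(p_n)$ with $0\leq t\leq b$ are distinct and very close to the points $x_t$. After parallel transport, each $B_t$ is therefore within less than $\eps$ of the derivative of $g_n$ at $g_n^t(p_n)$. Lemma~\ref{franks} gives a map in $\U$ that has the same periodic orbit and has return derivative zero at $p_n$. This orbit is a sink, and it is as close to $\Lambda$ as we wish.
\end{proof}

\subsection{Sets without critical points}

\begin{lemma}\label{regular}
Let $\gamma_n$ be periodic orbits of maps $g_n\to f$. Suppose that they converge in the Hausdorff distance to an infinite set $\Lambda$ that contains no critical point of $f$ and has no dominated splitting. Then there are maps $\tilde g_n\to f$, equal to $g_n$ on $\gamma_n$, such that for large $n$ all eigenvalues of the return derivative of $\tilde g_n$ along $\gamma_n$ have the same modulus.
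\end{lemma}

\begin{proof}
The periods tend to infinity. For large $n$, the derivatives along $\gamma_n$ and their inverses are uniformly bounded. Every full orbit in $\Lambda$ is a limit of shifts of the orbits $\gamma_n$, and the same holds along any subsequence.

Suppose that infinitely many $\gamma_n$ had dominated splittings with the same $\ell$. Their angles would be uniformly bounded below, because the derivatives have bounded inverses. A limit would then give a dominated splitting on $\Lambda$. So for each $\eps$ the second alternative of Lemma~\ref{bgv} holds for all large $n$, and Lemma~\ref{franks} realizes these perturbations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C} in case {\rm(b)}]
Almost every point is recurrent and has a dense orbit in $\Lambda$. So if $\Lambda$ contains a critical point, case (a) applies.

Otherwise, suppose that $\Lambda$ has no dominated splitting. Apply Theorem~\ref{B} and then Lemma~\ref{regular}. The function $\log|\det Df|$ is continuous near $\Lambda$. So the average of $\log|\det D\tilde g_n|$ over $\gamma_n$ tends to $\int\log|\det Df|\,d\mu\leq0$. The Lyapunov exponents of $\gamma_n$ are all equal, hence at most $o(1)$. Multiplying the derivatives along $\gamma_n$ by a suitable factor $1-o(1)$, by Lemma~\ref{franks}, turns $\gamma_n$ into a sink.
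\end{proof}

\section{Topological obstructions and generic maps}

If the forward orbit of $x$ is dense in $M$, then $x$ is recurrent and not periodic. So Proposition~\ref{recurrent} applies to any transitive map with $\Lambda=M$. So does Theorem~\ref{C}(a), when there is a critical point.

\begin{proof}[Proof of Corollary \ref{C1}]
If $f$ is partially hyperbolic, then all nearby maps have an invariant expanding cone field, and so have no sink.

Conversely, suppose that $f$ is not a limit of maps with a sink. By Theorem~\ref{C}, $M$ has a dominated splitting $E\oplus F$. The function $\log\|Df|_F\|$ is continuous on $M_f$. If $F$ is not uniformly expanded, this function has nonpositive integral for some ergodic probability of the shift. By domination and the uniform angle, the projection $\mu$ of this probability has top Lyapunov exponent at most $0$.

Given $\eps>0$, there are then $k\geq1$ and $\eta>0$ such that
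\[
\int\log\big(\|Df^k\|+\eta\big)\,d\mu<k\eps .
\]
The integrand is continuous in the point and in the map. So the same inequality holds for the maps $g_n$ and the periodic measures of Theorem~\ref{B}, when $n$ is large. Hence the top exponent of $\gamma_n$ is less than $\eps$. Multiplying the derivatives along $\gamma_n$ by $e^{-\eps}$ makes it a sink. As $\eps$ is arbitrary, Lemma~\ref{franks} shows that $f$ is a limit of maps with a sink, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $\mathcal O$ be the set of maps that have a sink or are diffeomorphisms with a source. It is open, and none of its elements is transitive. We show that every transitive $f$ lies in its closure. The transitive maps then lie in the boundary of $\mathcal O$, which is nowhere dense.

The map $f$ has no dominated splitting on $M$, since $E$ would be a proper nonzero subbundle of $TM$. If $f$ has a critical point, Theorem~\ref{C} gives $f\in\overline{\mathcal O}$.

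Otherwise $f$ is a covering map, say with $q$ sheets, and $\chi(M)=q\,\chi(M)$. We have $\chi(M)\neq0$, because a nowhere vanishing vector field would span a line subbundle. So $q=1$ and $f$ is a diffeomorphism. Proposition~\ref{recurrent} and Lemma~\ref{regular} give diffeomorphisms converging to $f$, each with a periodic orbit whose eigenvalues all have the same modulus. An arbitrarily small rescaling of the derivatives makes this orbit a sink or a source.

As for the examples, a line field on a closed surface forces $\chi(M)=0$. On $S^{2n}$, a proper nonzero subbundle and its complement would be orientable and would have vanishing Euler classes. This is impossible, since their product is the Euler class of $TS^{2n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Associate two compact sets to each $f$. The first is the closure of the set of periodic measures of its hyperbolic periodic orbits, in the space of probabilities on $M$. The second is the closure of the union of its sinks.

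Hyperbolic periodic orbits persist under perturbation. So both sets depend lower semicontinuously on $f$, and they are continuous at the points of a residual subset of $\End$. By Lemma~\ref{franks}, the orbits in Theorem~\ref{B} may be taken hyperbolic. At a point of continuity, the two assertions now follow from Theorems~\ref{B} and~\ref{C}.
\end{proof}

\begin{thebibliography}{LPPR21}

\bibitem[BDP03]{BDP}
C.~Bonatti, L.~J. D\'{\i}az, and E.~R. Pujals.
A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources.
\emph{Ann. of Math. (2)}, 158:355--418, 2003.

\bibitem[BGV06]{BGV}
C.~Bonatti, N.~Gourmelon, and T.~Vivier.
Perturbations of the derivative along periodic orbits.
\emph{Ergodic Theory Dynam. Systems}, 26:1307--1337, 2006.

\bibitem[Cas09]{Castro}
A.~Castro.
The ergodic closing lemma for nonsingular endomorphisms.
arXiv:0906.2031, 2009.

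\bibitem[Fra71]{Franks}
J.~Franks.
Necessary conditions for stability of diffeomorphisms.
\emph{Trans. Amer. Math. Soc.}, 158:301--308, 1971.

\bibitem[Ike94]{Ikeda}
H.~Ikeda.
An improvement of the $C^1$ closing lemma for endomorphisms.
\emph{Hokkaido Math. J.}, 23:427--437, 1994.

\bibitem[LPPR21]{LPPR}
C.~Lizana, R.~Potrie, E.~R. Pujals, and W.~Ranter.
Robust transitivity and domination for endomorphisms displaying critical points.
arXiv:2106.03291, 2021.

\bibitem[LR17]{LR}
C.~Lizana and W.~Ranter.
Topological obstructions for robustly transitive endomorphisms on surfaces.
arXiv:1711.02218, 2017.

\bibitem[Mai86]{Mai}
J.~Mai.
A simpler proof of $C^1$ closing lemma.
\emph{Sci. Sinica Ser. A}, 29:1020--1031, 1986.

\bibitem[Ma\~n82]{Mane}
R.~Ma\~n\'e.
An ergodic closing lemma.
\emph{Ann. of Math. (2)}, 116:503--540, 1982.

\bibitem[Mor92]{Moriyasu}
K.~Moriyasu.
The ergodic closing lemma for $C^1$ regular maps.
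\emph{Tokyo J. Math.}, 15:171--183, 1992.

\bibitem[Pug67]{Pugh}
C.~Pugh.
The closing lemma; An improved closing lemma and a general density theorem.
\emph{Amer. J. Math.}, 89:956--1009 and 1010--1021, 1967.

\bibitem[RS10]{RS}
A.~Rovella and M.~Sambarino.
The $C^1$ closing lemma for generic $C^1$ endomorphisms.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 27:1461--1469, 2010.

\bibitem[Wen91]{Wen91}
L.~Wen.
The $C^1$ closing lemma for non-singular endomorphisms.
\emph{Ergodic Theory Dynam. Systems}, 11:393--412, 1991.

\bibitem[Wen92]{Wen92}
L.~Wen.
The $C^1$ closing lemma for endomorphisms with finitely many singularities.
\emph{Proc. Amer. Math. Soc.}, 114:217--223, 1992.

\bibitem[You79]{Young}
L.-S. Young.
A closing lemma on the interval.
\emph{Invent. Math.}, 54:179--187, 1979.

\end{thebibliography}

\end{document}
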